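\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Hyp}{Hypothesis}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\newtheorem{Example}{Example}

\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fuj}{{\mathrm{Fuj}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Self-similarity for damped wave equations]{Asymptotic self-similarity of all global solutions\\ to semilinear damped wave equations}
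\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the damped wave equation with an energy-subcritical power nonlinearity and compactly supported data of any size. We prove that every global solution approaches the set of self-similar solutions of the corresponding semilinear heat equation. For the nonlinearity $|u|^p$ above the Fujita exponent, only blow-up, Gaussian decay and convergence to a unique threshold profile can occur. For absorption below that exponent, small solutions with nonzero mass converge, up to sign, to the very singular solution.
\end{abstract}

\keywords{semilinear damped wave equation, large data, diffusion phenomenon, self-similar solutions, threshold solutions}
\subjclass[2020]{35L71, 35B40, 35C06}
\maketitle

\section{Introduction}\label{sec:intro}

Our subject is the long-time behaviour of solutions of arbitrary size to the Cauchy problem
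\begin{equation}\label{eq:CP}
\begin{cases}
u_{tt}-\triangle u+u_t=f(u), & t\geq0,\ x\in\R^n,\\
u(0,x)=u_0(x),\\
u_t(0,x)=u_1(x),
\end{cases}
\end{equation}
where $f(u)$ is a power such as $|u|^p$ or $\pm|u|^{p-1}u$.

For $f(u)=|u|^p$, Todorova and Yordanov \cite{TY} and Zhang \cite{Zh} showed that the small data theory is governed by the Fujita exponent $p_\Fuj=1+2/n$. D'Abbicco and Lucente \cite{DL} extended the nonexistence part to time-dependent speed and damping, by multiplying the equation by a positive solution of the adjoint equation. Above $p_\Fuj$, small solutions behave like a multiple of the heat kernel, see \cite{GR,Kar}. Some larger data are covered by potential well arguments \cite{NO}, and data with negative energy blow up \cite{Le}. These results do not say what a general global solution does, nor what lies between decay and blow-up.

With the absorbing term $-|u|^{p-1}u$ all solutions are global. For $p>p_\Fuj$, Gaussian asymptotics are known in low dimensions or for larger powers \cite{INZ,Kar}. For $p<p_\Fuj$, solutions are expected to be asymptotically self-similar. Upper bounds with the expected rate were proved in \cite{NZ}. Self-similar asymptotics were obtained for $p$ close to $p_\Fuj$ \cite{HKN}, and in one dimension for data close to a self-similar solution \cite{Ha}.

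For the heat equation $u_t-\triangle u=f(u)$ these questions were studied by Escobedo and Kavian \cite{EK}, Kavian \cite{Kav} and Kawanago \cite{Kaw}, with the help of scaling, smoothing and comparison. None of the three is available for \eqref{eq:CP}. For the damped Klein--Gordon equation, global solutions have been classified in the radial case \cite{BRS} and in one dimension \cite{CMY}; there the dynamics is organized by stationary solutions. We know of no earlier description of all global solutions to \eqref{eq:CP} with a source term. We give one, in every dimension and without symmetry.

\begin{Hyp}\label{Hyp}
We assume that $p>1$, $(n-2)p<n+2$, and $f(u)=f_\pm|u|^p$ for $\pm u\geq0$, where $f_+,f_-\in\R\setminus\{0\}$. We put
\[ k=\frac1{p-1},\qquad F(u)=\frac{uf(u)}{p+1}. \]
The data belong to $X_R$, the space of pairs in $H^1\times L^2$ supported in $\{|x|\leq R\}$, for some $R>0$.
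\end{Hyp}

\begin{Def}\label{Def:sol}
A \emph{solution} on $[0,T)$ is a function $u\in\mathcal C([0,T),H^1)\cap\mathcal C^1([0,T),L^2)$, supported in $\{|x|\leq R+t\}$, which satisfies in the sense of distributions both \eqref{eq:CP} and the balance laws
\[ \partial_te-\dv(u_t\nabla u)=-u_t^2,\qquad (\partial_t+1)(u_t\nabla u)-\dv(\nabla u\otimes\nabla u)=\nabla(u_t^2-e), \]
where $e=\frac12(u_t^2+|\nabla u|^2)-F(u)$.
\end{Def}

We recall the standard local theory (see \cite{GV,GV2}; the substitution $u=e^{-t/2}v$ removes the damping). Each datum in $X_R$ has a unique maximal solution, defined on some interval $[0,T)$. If $T<\infty$, then $\|u\|_{H^1}+\|u_t\|_2\to\infty$ as $t\to T$. For $T'<T$, the solutions with nearby data exist on $[0,T']$ and depend continuously on the data in the energy norm. The balance laws follow by mollification, using the Strichartz bounds of the solution when $(n-2)p>n$.

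\begin{Def}
Let $\rho(y)=e^{|y|^2/4}$. A \emph{profile} is a solution $W\in H^1_\rho=H^1(\R^n,\rho\,dy)$ to
\begin{equation}\label{eq:profile}
\triangle W+\tfrac12\,y\cdot\nabla W+kW+f(W)=0.
\end{equation}
We denote the set of profiles by $\cS$.
\end{Def}

Equation \eqref{eq:profile} says that $t^{-k}W(x/\sqrt t)$ solves $u_t-\triangle u=f(u)$.

\begin{Thm}\label{Thm:main}
Assume Hypothesis \ref{Hyp} and let $u$ be a global solution to \eqref{eq:CP}. Then the set $\Omega$ of limit points of $t^ku(t,\sqrt t\,\cdot)$ in $L^1\cap H^1$, as $t\to\infty$, is a nonempty, compact, connected subset of $\cS$, and
\[ \lim_{t\to\infty}\Big(\inf_{W\in\Omega}\big\|t^ku(t,\sqrt t\,\cdot)-W\big\|_{L^1\cap H^1}+t^{k+\frac12-\frac n4}\|u_t(t)\|_2\Big)=0. \]
\end{Thm}

\begin{Rem}
In particular, every global solution satisfies, for $t\geq1$ and $1\leq q\leq p+1$,
\[ \|u(t)\|_q\lesssim t^{-k+\frac n{2q}},\qquad \|\nabla u(t)\|_2+\|u_t(t)\|_2\lesssim t^{-k-\frac12+\frac n4}. \]
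The last exponent is negative by Hypothesis \ref{Hyp}. Theorems \ref{Thm:source} and \ref{Thm:abs} show that these rates are attained.
\end{Rem}

For $f(u)=|u|^p$ and $p>p_\Fuj$ there is exactly one positive profile $W_*$. Existence is due to Haraux and Weissler \cite{HW}. Profiles are classical and decay like a Gaussian \cite{EK}, positive ones are radial \cite{NS}, and the radial one is unique \cite{Ya,DH}.

\begin{Thm}\label{Thm:source}
Assume Hypothesis \ref{Hyp} with $f(u)=|u|^p$ and $p>p_\Fuj$. Each maximal solution to \eqref{eq:CP} has exactly one of the following properties.
\begin{itemize}
\item[(B)] It blows up in finite time.
\item[(D)] It is global, $f(u)\in L^1((0,\infty)\times\R^n)$, and $t^{n/4}\|u(t)-m\,\Gamma_t\|_2\to0$, where $\Gamma_t$ is the heat kernel and $m=\int(u_0+u_1)\,dx+\iint f(u)\,dx\,dt$.
\item[(T)] It is global and $t^ku(t,\sqrt t\,\cdot)\to W_*$ in $L^1\cap H^1$.
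\end{itemize}
The data of type {\rm(D)} form an open subset of $X_R$. If $(n-1)(p-1)<4$, so do the data of type {\rm(B)}. In this case, whenever $\int|u_0|^pu_0\,dx>0$, there is $\varepsilon_*>0$ such that $\varepsilon(u_0,u_1)$ is of type {\rm(D)} for $0\leq\varepsilon<\varepsilon_*$ and of type {\rm(T)} for $\varepsilon=\varepsilon_*$.
\end{Thm}

For $f(u)=-|u|^{p-1}u$ and $p<p_\Fuj$ there is exactly one positive profile $V$, that of the \emph{very singular solution}, see \cite{BPT,EK}.

\begin{Thm}\label{Thm:abs}
Let $f(u)=-|u|^{p-1}u$ with $1<p<p_\Fuj$, and let $(u_0,u_1)\in X_R$ satisfy $\int(u_0+u_1)\,dx>0$. For every sufficiently small $\varepsilon>0$, the solution with data $\varepsilon(u_0,u_1)$ satisfies $t^ku(t,\sqrt t\,\cdot)\to V$ in $L^1\cap H^1$.
\end{Thm}

\begin{Rem}
Theorem \ref{Thm:main} does not assert that $\Omega$ is a single point when $\cS$ contains a continuum. We do not prove that (T) occurs when $(n-1)(p-1)\geq4$, and we do not treat the variable coefficients of \cite{DL}.
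\end{Rem}

The main difficulty is to keep a large solution inside the parabolic region, which is much thinner than the light cone. We use the auxiliary functions of \cite{DL} as weights for the energy. Each exponential solution of the adjoint equation produces an exact Lyapunov functional in a moving frame. Such functionals go back to Fife and McLeod \cite{FM}, and were used for damped wave fronts by Gallay and Joly \cite{GJ}. Levine's concavity method \cite{Le} shows that they are nonnegative along a global solution. A translation identity, known for travelling waves \cite{Mu}, then shows that they decay. Using all small speeds at once gives a Gaussian bound for \emph{every} global solution. With this bound, the inertial term becomes an integrable perturbation of the functional of \cite{EK,Kav}, written in the variables of Gallay and Raugel \cite{GR}.

Section \ref{sec:method} contains these estimates. Theorem \ref{Thm:main} is proved in Section \ref{sec:proof}. In Section \ref{sec:examples} we apply it to the model nonlinearities and prove Theorems \ref{Thm:source} and \ref{Thm:abs}.

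\subsection{Notation}
\begin{itemize}
\item[-] Integrals with no domain are over $\R^n$, and $\|\cdot\|_q$ is the norm of $L^q(\R^n)$.
\item[-] We put $D=\|u_0\|_{H^1}^2+\|u_1\|_2^2+\|u_0\|_{p+1}^{p+1}$.
\item[-] Constants $C$ depend only on $n,p,f,R$, unless we say otherwise. Constants $C_0$ may also depend on an upper bound for $D$.
\item[-] We put $\lambda=\min\{|f_+|,|f_-|\}$ and $h_0(u)=|u|\sgn f(u)$. Then $h_0$ is linear on each half-line, $|h_0'|=1$, and $f(u)h_0(u)\geq\lambda|u|^{p+1}$.
\item[-] All identities below come from the multipliers $\phi u_t$, $\phi\,\partial_{x_j}u$ and $\phi h(u)$, with $\phi$ smooth and $h$ Lipschitz. They are therefore valid for the solutions of Definition \ref{Def:sol}.
\end{itemize}

\section{A modified energy method}\label{sec:method}

Throughout this section $u$ is a global solution.

\subsection{Moving frames}

Given $\xi\in\R^n$, let $\sigma\geq0$ solve $\sigma+\sigma^2=|\xi|^2$, and let $c=\xi/(1+\sigma)$. Then $e^{\xi\cdot x-\sigma t}=e^{\xi\cdot(x-ct)}$ is annihilated by the adjoint operator $\partial_t^2-\triangle-\partial_t$. We put
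\[ v(t,x)=u(t,x+ct),\qquad g(x)=e^{\xi\cdot x},\qquad A=\mathrm{Id}-c\otimes c. \]
Since $A\xi=c$, equation \eqref{eq:CP} becomes
\begin{equation}\label{eq:v}
v_{tt}-2c\cdot\nabla v_t+v_t=g^{-1}\dv(gA\nabla v)+f(v).
\end{equation}
Moreover $c\cdot\nabla g=\sigma g$ and $(c\cdot\nabla v)^2\leq\sigma A\nabla v\cdot\nabla v$. We define
\begin{gather*}
\sK=\int gv_t^2,\qquad \sG=\int g\,A\nabla v\cdot\nabla v,\qquad \sN=\frac12\int gv^2,\qquad \sP=\int g|v|^{p+1},\\
\sE=\frac{\sK+\sG}2-\int gF(v),\qquad \sQ=\int gv_t\,c\cdot\nabla v,\\
\sB=\sQ-\int g(c\cdot\nabla v)^2,\qquad \sJ=\int gv_th_0(v),
\end{gather*}
and $\beta=1+2\sigma$. Let $|\xi|\leq1$. Multiplying \eqref{eq:v} by $gv_t$, $g\,c\cdot\nabla v$, $gv$ and $gh_0(v)$, we obtain respectively
\begin{align}
\sE'&=-(1+\sigma)\sK,\label{eq:E}\\
\sB'+\sQ&=\sigma(\sE-\sK),\label{eq:B}\\
\sN''+\beta\sN'&=\tfrac{p+3}2\,\sK+\tfrac{p-1}2\,\sG-2\sQ-(p+1)\sE,\label{eq:N}\\
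\lambda\sP&\leq\sJ'+\beta\sJ+C(\sK+\sG).\label{eq:J}
\end{align}
From $2\sigma\sN=-2\int gv\,c\cdot\nabla v$ and the Cauchy--Schwarz inequality we get
\begin{equation}\label{eq:CS}
\sigma\sN\leq2\sG,\qquad |\sQ|\leq\sqrt{\sigma\sK\sG},\qquad |\sB|\leq\sqrt{\sigma\sK\sG}+\sigma\sG,\qquad |\sN'|,|\sJ|\leq\sqrt{2\sN\sK}.
\end{equation}
Let $\eta=(p-1)/8$. We fix $\xi_0\in(0,1]$ so small that $\sqrt\sigma\leq2\eta$ and $(p+1)(1+\sigma)\geq2(1+\eta)\beta$ for $|\xi|\leq\xi_0$. For these $\xi$, identity \eqref{eq:N} gives
\begin{equation}\label{eq:N2}
\sN''+\beta\sN'\geq2(1+\eta)\sK+2\eta\,\sG-(p+1)\sE.
\end{equation}

\begin{Lem}\label{Lem:Levine}
For $|\xi|\leq\xi_0$ and $t\geq0$ we have
\[ 0\leq\sE(t)\leq CD,\qquad \int_0^\infty\sK\,dt\leq CD,\qquad \sN(t)+\int_0^t(\sG+\sP)\,dt'\leq CD(1+t). \]
\end{Lem}

\begin{proof}
Suppose that $\sE(t_0)=-b<0$. For $t_1>0$ and $t_0\leq t\leq T$ we put
\[ \Phi(t)=\sN(t)+\beta\int_{t_0}^t\sN+\beta(T-t)\sN(t_0)+\frac b2(t-t_0+t_1)^2,\qquad \Psi(t)=\sK(t)+\beta\int_{t_0}^t\sK+b. \]
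Then $\Phi'=\sN'+\beta\int_{t_0}^t\sN'+b(t-t_0+t_1)$, so that $(\Phi')^2\leq2\Phi\Psi$. By \eqref{eq:E} and \eqref{eq:N2}, $\Phi''\geq2(1+\eta)\Psi$. Hence $\Phi^{-\eta}$ is concave and positive on $[t_0,T]$. This forces $\eta(T-t_0)\Phi'(t_0)<\Phi(t_0)$, that is,
\[ \eta(T-t_0)\big(\sN'(t_0)+bt_1\big)<\big(1+\beta(T-t_0)\big)\sN(t_0)+\tfrac12bt_1^2. \]
This is false if we take first $t_1$ and then $T$ large. Therefore $\sE\geq0$, and \eqref{eq:E} gives the first two claims.

The bound on $\sN$ follows from $|(\sqrt{2\sN})'|\leq\sqrt\sK$. For $\sG$, and then for $\sP$, we integrate \eqref{eq:N2} and \eqref{eq:J} over $[0,t']$, average over $t'\in[t,t+1]$, and use \eqref{eq:CS}.
\end{proof}

\begin{Prop}\label{Prop:Gauss}
There exist $\kappa,t_0>0$, depending only on $n,p,f,R$, such that
\[ \int_{t_0}^\infty t^{-2-\frac n2}\int\exp\Big(\frac{1+\kappa}{4t}\min\{|x|,\xi_0t\}^2\Big)\big(u_t^2+|\nabla u|^2+u^2+|u|^{p+1}\big)\,dx\,dt\leq CD. \]
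\end{Prop}

\begin{proof}
Let $0<|\xi|\leq\xi_0$, $0<\kappa\leq1/4$ and $T>0$. We put
\[ \omega(t)=\exp\big(\kappa\sigma\min\{t,2T-t\}\big),\qquad \av{\phi}=\int_0^\infty\omega\phi\,dt. \]
By Lemma \ref{Lem:Levine}, $\av{\sK+\sG+\sN+\sP}$ is finite, and we may integrate by parts with no contribution from $t=\infty$. Thus $|\av{\phi'}|\leq CD+\kappa\sigma\av{|\phi|}$ for $\phi=\sE,\sB,\sN',\sJ$. Together with \eqref{eq:CS} and $\sE\geq0$, relations \eqref{eq:E}, \eqref{eq:B} and \eqref{eq:N2} give
\begin{align*}
\av{\sK}&\leq CD+\kappa\sigma\av{\sE},\\
\sigma\av{\sE}&\leq CD+\av{\sK}+2\av{\sqrt{\sigma\sK\sG}}+\kappa\sigma\av{\sG},\\
\sigma\av{\sG}&\leq C\big(D+\sigma\av{\sE}+\av{\sqrt{\sigma\sK\sG}}\big).
\end{align*}
Here $C$ does not depend on $\kappa$, $\xi$ or $T$. For small $\kappa$, the last two lines and Young's inequality yield $\sigma\av{\sE+\sG}\leq C(D+\av{\sK})$. After decreasing $\kappa$ once more, the first line gives $\av{\sK+\sigma\sG}\leq CD$. Then $\av{\sigma\sP+\sigma^2\sN}\leq CD$ by \eqref{eq:J} and \eqref{eq:CS}.

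We let $T\to\infty$, return to $u$, and use $|\xi|^2/2\leq\sigma\leq|\xi|^2$. The result is
\[ |\xi|^4\int_0^\infty\!\!\int e^{\xi\cdot x-(1-\kappa)|\xi|^2t}\big(u_t^2+|\nabla u|^2+u^2+|u|^{p+1}\big)\,dx\,dt\leq CD. \]
Integration over $|\xi|\leq\xi_0$ produces the weight
\[ \Theta(t,x)=\int_{|\xi|\leq\xi_0}|\xi|^4e^{\xi\cdot x-(1-\kappa)|\xi|^2t}\,d\xi, \]
which is radial and increasing in $|x|$. If $|x|\leq\xi_0t$ and $t$ is large, the domain of integration contains the ball with centre $x/(2(1-\kappa)t)$ and radius $t^{-1/2}$. This ball alone gives $\Theta\gtrsim t^{-2-n/2}\exp(|x|^2/(4(1-\kappa)t))$, and the claim follows.
\end{proof}

\subsection{Similarity variables}

We put
\[ s=\log t,\quad y=\frac x{\sqrt t},\quad \tau=e^{-s},\quad w(s,y)=t^ku(t,x),\quad z(s,y)=t^{k+1}u_t(t,x), \]
and $\Lambda=\frac12y\cdot\nabla+k$. Then \eqref{eq:CP} reads
\begin{equation}\label{eq:w}
w_s=z+\Lambda w,\qquad (\tau z)_s-\tau\Lambda z+w_s=\rho^{-1}\dv(\rho\nabla w)+kw+f(w).
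\end{equation}
Let $r=e^{s/8}$ and $\zeta(s,y)=\zeta_0(|y|/r)$, where $\zeta_0$ is a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We put
\[ \varrho=\zeta^2\rho,\qquad \mathbf w=z^2+w_s^2+|\nabla w|^2+w^2+|w|^{p+1}. \]
We work on $s\geq s_1$, where $s_1=s_1(n,p,f,R)$ is large and will be increased finitely many times. The constants that multiply positive powers of $\tau$ below do not depend on $s_1$.

We denote by $\nu(s)$ any nonnegative function such that $\int_{s_1}^\infty e^{js}\nu\,ds\leq C_jD$ for every $j$. On the support of $w$ we have $|y|\leq Ce^{s/2}$. Hence Proposition \ref{Prop:Gauss} shows that, for some $a=a(n,p)\geq1$ and every $j$,
\begin{equation}\label{eq:tail}
\int_{s_1}^\infty e^{-as}\int\varrho\,\mathbf w\,dy\,ds\leq CD,\qquad \int_{|y|\geq r}(1+|y|)^j\min\{\rho,e^{r^2}\}\,\mathbf w\,dy\leq\nu.
\end{equation}
Indeed, for $|y|\geq r$ the weight in that proposition leaves a spare factor $e^{\kappa r^2/4}$. In particular, every term in which a derivative falls on $\zeta$ is $O(\nu)$. By \eqref{eq:tail} we may fix $s_0\in[s_1,s_1+1]$ such that $\int\varrho\,\mathbf w\,dy\leq CD$ at $s=s_0$.

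Let $h$ be linear on each half-line, with $h(0)=0$ and $|h'|\leq1$. We define
\begin{gather*}
K=\int\varrho w_s^2,\qquad G=\int\varrho|\nabla w|^2,\qquad M=\int\varrho w^2,\qquad P=\int\varrho|w|^{p+1},\\
H=\int\varrho\Big(\frac\tau2w_s^2-\frac\tau2(\Lambda w)^2+\frac12|\nabla w|^2-\frac k2w^2-F(w)\Big),\qquad I_h=\int\varrho\Big(\frac w2+\tau z\Big)h(w).
\end{gather*}
We write $I=I_h$ when $h(w)=w$. The symbol $\cR$ stands for any function such that
\[ |\cR|\leq C\tau^{1/2}(K+G+M)+\nu. \]

\begin{Lem}\label{Lem:id}
For $s\geq s_1$ we have
\begin{gather}
H'=-K+\cR,\qquad H=\tfrac12G-\tfrac k2M-\int\varrho F(w)+\cR,\label{eq:H}\\
I_h'=\int\varrho\big(-h'(w)|\nabla w|^2+kwh(w)+f(w)h(w)\big)+\cR,\qquad I_h=\frac12\int\varrho\,wh(w)+\cR.\label{eq:I}
\end{gather}
Moreover, for every $\delta>0$,
\begin{equation}\label{eq:Hardy}
\tfrac n2M\leq G+\nu,\qquad M\leq\delta(G+P)+C_\delta+\nu.
\end{equation}
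\end{Lem}

\begin{proof}
We multiply \eqref{eq:w} by $\varrho w_s$ and by $\varrho h(w)$. Since $w_s=z+\Lambda w$, the inertial terms can be written as
\begin{align*}
\big((\tau z)_s-\tau\Lambda z\big)w_s&=\partial_s\Big(\frac\tau2w_s^2-\frac\tau2(\Lambda w)^2\Big)-\frac\tau2z^2-\tau\Big(\frac y2\cdot\nabla+2k\Big)(zw_s),\\
\big((\tau z)_s-\tau\Lambda z\big)h(w)&=\partial_s\big(\tau zh(w)\big)-\tau\Lambda\big(zh(w)\big)-\tau zh'(w)\Big(w_s-\frac y2\cdot\nabla w\Big).
\end{align*}
We integrate by parts, using $\dv(\rho y/2)=\rho(n/2+|y|^2/4)$. On the support of $\zeta$ we have
\[ |y|\leq2r,\qquad |\Lambda w|\leq r|\nabla w|+k|w|,\qquad |z|\leq|w_s|+|\Lambda w|. \]
So, apart from the derivatives in $s$, the inertial terms contribute at most $C\tau r^4(K+G+M)+\nu$. As $\tau r^4=\tau^{1/2}$, this proves \eqref{eq:H} and \eqref{eq:I}.

Expanding $\int\rho|\nabla\phi+\theta y\phi|^2\geq0$ with $\theta=1/2$ and $\theta=1/4$, we find
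\begin{equation}\label{eq:Poinc}
\frac n2\int\rho\phi^2\leq\int\rho|\nabla\phi|^2,\qquad \int\rho|y|^2\phi^2\leq16\int\rho|\nabla\phi|^2.
\end{equation}
We apply this to $\phi=\zeta w$. The first inequality gives the first part of \eqref{eq:Hardy}. The second one controls the part of $M$ outside a large ball, and inside the ball we use Young's inequality.
\end{proof}

The inequalities \eqref{eq:Poinc} also show that the embedding $H^1_\rho\subset L^2_\rho$ is compact.

\begin{Prop}\label{Prop:bound}
For every $S\geq s_0$ and every $j$,
\begin{equation}\label{eq:bound}
\int_{s_0}^\infty K\,ds+\int_S^{S+1}(G+M+P)\,ds\leq C_0,\qquad \int_S^{S+1}\!\!\int(1+|y|)^j\,\mathbf w\,dy\,ds\leq C_0(j).
\end{equation}
In particular, $\int_S^\infty|\cR|\,ds\leq C_0e^{-S/2}$.
\end{Prop}

\begin{proof}
By \eqref{eq:H} and \eqref{eq:I},
\[ I'=\tfrac{p-1}2G-\tfrac12M-(p+1)H+\cR,\qquad I_{h_0}'\geq\lambda P-G-kM+\cR. \]
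Therefore $Y=I+\frac{p-1}4I_{h_0}$ satisfies
\[ Y'\geq\tfrac{p-1}4(G+\lambda P)-CM-(p+1)H+\cR,\qquad |Y|\leq CM+\cR. \]
We multiply by $\omega_S(s)=e^{-a|s-S|}$ and integrate over $[s_0,\infty)$. By \eqref{eq:tail} all the integrals converge, and $\int\omega_SY'\leq C_0+a\int\omega_S|Y|$. We absorb the terms in $M$ by the second inequality in \eqref{eq:Hardy}, and the terms in $\tau^{1/2}G$ by increasing $s_1$. This gives
\begin{equation}\label{eq:step}
C^{-1}\int\omega_S(G+P)\leq C_0+(p+1)\int\omega_SH+C\int\omega_S\tau^{1/2}K.
\end{equation}
On the other hand, \eqref{eq:H} and \eqref{eq:Hardy} imply
\[ H(s)\leq C_0-\frac12\int_{s_0}^sK+C\int_{s_0}^s\tau^{1/2}G. \]
Let $\tilde\omega_S(s)=\int_s^\infty\omega_S$. By Fubini's theorem,
\[ \int\omega_SH\leq C_0-\frac12\int\tilde\omega_SK+C\int\tilde\omega_S\tau^{1/2}G. \]
We have $a\tilde\omega_S=\omega_S$ on $[S,\infty)$, and $1\leq a\tilde\omega_S\leq2$ on $[s_0,S]$. Thus, for large $s_1$, inequality \eqref{eq:step} becomes
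\begin{equation}\label{eq:step2}
\int\omega_S(G+P)+\int_{s_0}^SK\leq C_0+C\int_{s_0}^S\tau^{1/2}G.
\end{equation}
The quantity $\Xi(S)=\sup_{s_0\leq S'\leq S}\int\omega_{S'}G$ is finite. Splitting $[s_0,S]$ into unit intervals, we bound the last term of \eqref{eq:step2} by $Ce^{-s_1/2}\Xi(S)$. Hence $\Xi\leq C_0$ if $s_1$ is large, and \eqref{eq:step2} gives the first estimate in \eqref{eq:bound}. The second one follows from the first and from \eqref{eq:tail}.
\end{proof}

\begin{Lem}\label{Lem:comp}
Let $w^j$ correspond to global solutions whose data are bounded in $X_R$, and let $S_j\to\infty$. Along a subsequence there is a function $w_*$ such that, on every compact interval $J$,
\begin{itemize}
\item $(\zeta w^j)(S_j+\cdot)\to w_*$ in $\mathcal C(J,L^2_\rho)$, and weakly in $L^2(J,H^1_\rho)$;
\item $w^j(S_j+\cdot)\to w_*$ in $\mathcal C(J,L^1\cap L^2)$ and in $L^p(J\times\R^n)$.
\end{itemize}
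Moreover, $\partial_sw_*=\triangle w_*+\Lambda w_*+f(w_*)$.
\end{Lem}

\begin{proof}
By \eqref{eq:bound}, the functions $(\zeta w^j)(S_j+\cdot)$ are bounded in $L^2(J,H^1_\rho)\cap H^1(J,L^2_\rho)$. This set is precompact in $\mathcal C(J,L^2_\rho)$, by the compact embedding and the Arzel\`a--Ascoli theorem. By \eqref{eq:tail}, $((1-\zeta)w^j)(S_j+\cdot)\to0$ in $H^1(J,L^2((1+|y|)^{n+1}dy))$, hence in $\mathcal C(J,L^1\cap L^2)$. Interpolation with the bound in $L^{p+1}(J\times\R^n)$ gives the convergence in $L^p$. Finally $\tau z^j\to0$ in $L^2$, so we can pass to the limit in \eqref{eq:w}.
\end{proof}

\section{Proof of Theorem \ref{Thm:main}}\label{sec:proof}

\begin{proof}
\emph{Convergence in $L^1\cap L^2$.} We apply Lemma \ref{Lem:comp} to the single solution $w$. Since $\int^\infty K\,ds<\infty$, each limit $w_*$ is independent of $s$, so it is a profile $W$. By \eqref{eq:bound}, $\|W\|_{H^1_\rho}\leq C_0$. Therefore $w(s)$ approaches, in $L^1\cap L^2$, a set $\Omega\subset\cS$ of limit points which is bounded in $H^1_\rho$.

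\emph{Boundedness in $H^1$.} Let $\gamma=2k+1-n/2$, which is positive by Hypothesis \ref{Hyp}. We put
\[ \mathcal E(s)=\int\Big(\frac\tau2z^2+\frac12|\nabla w|^2-F(w)\Big)dy. \]
Then $\mathcal E(s)=t^\gamma\sE(t)$, where $\sE$ is the energy with $\xi=0$. Since $\sE$ is nonnegative and nonincreasing,
\begin{equation}\label{eq:mean}
\mathcal E(s)\leq\frac{e^{\gamma\delta}}\delta\int_{s-\delta}^s\mathcal E(s')\,ds'\qquad\text{for every }\delta>0.
\end{equation}
By \eqref{eq:bound}, $\mathcal E$ is bounded for large $s$. Hence
\begin{equation}\label{eq:barrier}
\|\nabla w(s)\|_2^2\leq C_0+C\|w(s)\|_{p+1}^{p+1}.
\end{equation}
Let $C_1=\sup_\Omega\|W\|_{p+1}$ and $\vartheta=n(p-1)/(2(p+1))<1$. The Gagliardo--Nirenberg inequality gives
\[ \|w-W\|_{p+1}\leq C\|w-W\|_2^{1-\vartheta}\|\nabla(w-W)\|_2^\vartheta. \]
Thus, for any fixed $L$ and all sufficiently large $s$, the condition $\|\nabla w(s)\|_2\leq L$ implies $\|w(s)\|_{p+1}\leq C_1+1$. We choose $L^2$ larger than $C_0+C(C_1+1)^{p+1}$, and larger than all the integrals $\int_S^{S+1}\|\nabla w\|_2^2\,ds$ with $S\geq s_0$. By \eqref{eq:barrier}, the continuous function $\|\nabla w(s)\|_2$ does not take the value $L$ for large $s$. It is below $L$ somewhere in each unit interval, so it stays below $L$.

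\emph{Convergence in $H^1$.} Let $S_j\to\infty$ be such that $w_j=w(S_j+\cdot)$ tends to $W\in\Omega$ as in Lemma \ref{Lem:comp}, and let $z_j=z(S_j+\cdot)$. By the previous step, $w_j\to W$ in $\mathcal C([-1,1],L^{p+1})$. By \eqref{eq:bound} and \eqref{eq:w}, $z_j\to-\Lambda W$ weakly in $L^2((-1,1)\times\R^n)$.

We test the equation $(\tau z)_s-\tau\Lambda z+z=\triangle w+f(w)$ with $\phi(s-S_j)w$, where $\phi\in\mathcal C_c^\infty(-1,1)$. The inertial terms are $O(e^{-S_j})$ by \eqref{eq:bound}. Therefore
\[ \iint\phi|\nabla w_j|^2=\iint\phi\big(f(w_j)-z_j\big)w_j+o(1)\longrightarrow\iint\phi\big(f(W)+\Lambda W\big)W=\iint\phi|\nabla W|^2. \]
Hence $\nabla w_j\to\nabla W$ in $L^2((-1/2,1/2)\times\R^n)$. We use \eqref{eq:mean} at $s=S_j$, and let first $j\to\infty$ and then $\delta\to0$. This yields
\[ \limsup_{j\to\infty}\mathcal E(S_j)\leq\int\Big(\frac12|\nabla W|^2-F(W)\Big)dy. \]
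Since $\int F(w(S_j))\to\int F(W)$, we get
\[ \limsup_{j\to\infty}\big(e^{-S_j}\|z(S_j)\|_2^2+\|\nabla w(S_j)\|_2^2\big)\leq\|\nabla W\|_2^2. \]
As $w(S_j)\to W$ weakly in $H^1$, the convergence is strong and $e^{-S_j}\|z(S_j)\|_2^2\to0$.

Every sequence $S_j\to\infty$ has such a subsequence, and $\tau^{1/2}\|z\|_2=t^{k+1/2-n/4}\|u_t\|_2$. This proves the limit in the statement. The orbit $w(s)$ is continuous and asymptotically compact in $L^1\cap H^1$, so $\Omega$ is compact and connected.
\end{proof}

\section{Examples}\label{sec:examples}

We first show that, above $p_\Fuj$, the zero profile is stable and leads to Gaussian decay. The proof is a weighted energy estimate in the spirit of \cite{GR,TY}.

\begin{Prop}\label{Prop:stable}
Assume Hypothesis \ref{Hyp} and $p>p_\Fuj$. There exist $\ell,t_1,\varepsilon_1>0$ with the following property. If a maximal solution satisfies
\begin{equation}\label{eq:small}
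\int\Big(1+\frac{|y|^2}{4\ell}\Big)^\ell\big(w^2+|\nabla w|^2+\tau z^2\big)dy<\varepsilon_1
\end{equation}
at some time $t\geq t_1$, then it has property {\rm(D)} of Theorem \ref{Thm:source}. This applies to every global solution with $0\in\Omega$.
\end{Prop}

\begin{proof}
We fix $\delta>0$ with $p\delta<n(p-1)-2$ and put $\alpha=n/2-\delta$. Then $\alpha>2k-n/2$. Let
\[ q=\Big(1+\frac{|x|^2}{4\ell t}\Big)^{-1},\qquad \psi=-\ell\log q. \]
We have $t\psi_t=-\ell(1-q)$, $t|\nabla\psi|^2=\ell q(1-q)$ and $t\triangle\psi=\frac n2q-q(1-q)$. Therefore
\[ t(\psi_t+|\nabla\psi|^2-\triangle\psi)\leq-\frac n2+\frac{(n+2)^2}{16\ell}. \]
We choose $\ell>n$ and $\theta\in(0,1)$ so that $(n+2)^2/(16\ell)+n\theta\leq\delta/2$.

Let $M_\ell,G_\ell,K_\ell,P_\ell$ be the integrals of $u^2,|\nabla u|^2,u_t^2,|u|^{p+1}$ against $e^\psi dx$. We put
\[ I_\ell=\frac12M_\ell+\int e^\psi uu_t,\qquad E_\ell=\frac{K_\ell+G_\ell}2-\int e^\psi F(u),\qquad Z=M_\ell+t(G_\ell+K_\ell). \]
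The left-hand side of \eqref{eq:small} equals $t^{2k-n/2}Z$. The multiplier $e^\psi u$ gives
\[ I_\ell'=K_\ell-G_\ell+\int e^\psi\Big(\psi_tuu_t+\frac12(\psi_t+|\nabla\psi|^2+\triangle\psi)u^2+uf(u)\Big). \]
Expanding $\int e^\psi|\nabla u+u\nabla\psi|^2\geq0$, we get $G_\ell\geq\int e^\psi u^2\triangle\psi$. We apply this to $(1-\theta)G_\ell$, and we also use the multiplier $e^\psi u_t$. It follows that
\begin{align*}
I_\ell'&\leq K_\ell+\frac\ell t\sqrt{M_\ell K_\ell}-\theta G_\ell-\frac{2\alpha+\delta}{4t}M_\ell+CP_\ell,\\
E_\ell'&\leq-\frac12K_\ell+\frac Ct(G_\ell+P_\ell).
\end{align*}
For a small $\theta'>0$ and a large $t_1$, the function $L=I_\ell+\theta'tE_\ell$ thus satisfies
\[ L'+\frac\alpha tL\leq-\frac\theta2G_\ell-\frac\delta{8t}M_\ell+CP_\ell,\qquad t\geq t_1. \]
The Gagliardo--Nirenberg inequality, applied to $e^{\psi/2}u$, gives
\[ tP_\ell\leq C\big(t^{2k-n/2}Z\big)^{(p-1)/2}(M_\ell+tG_\ell). \]
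So, as long as $t^{2k-n/2}Z$ is small, we have $L\approx Z$ and $(t^\alpha L)'\leq0$. Since $\alpha>2k-n/2$, a continuity argument shows that \eqref{eq:small} implies global existence and $Z\lesssim t^{-\alpha}$. Consequently
\begin{equation}\label{eq:decay}
\|u(t)\|_j\lesssim(1+t)^{-\frac n2(1-\frac1j)+\frac\delta2},\qquad 1\leq j\leq p+1.
\end{equation}
By the choice of $\delta$, the function $\|f(u)\|_1$ is integrable in time.

Let $U(t)\phi$ solve the linear equation with data $(0,\phi)$. We recall the following consequences of its Fourier representation (see \cite{Ma,Kar}). For $1\leq j\leq2$,
\[ \|U(t)\phi\|_2\lesssim(1+t)^{-\frac n2(\frac1j-\frac12)}\|\phi\|_j+e^{-t/2}\|\phi\|_{H^{-1}}. \]
Moreover $\|U(t)\phi-\Gamma_t\int\phi\|_2=o(t^{-n/4})$ for $\phi\in L^1\cap H^{-1}$, and $\|U'(t)u_0\|_2=o(t^{-n/4})$. Now
\[ u(t)=U'(t)u_0+U(t)(u_0+u_1)+\int_0^tU(t-t')f(u(t'))\,dt'. \]
By dominated convergence, the integral over $[0,t/2]$ equals $\Gamma_t\iint f(u)+o(t^{-n/4})$ in $L^2$. On $[t/2,t]$ we take $j=(p+1)/p$, for which $L^j\subset H^{-1}$. By \eqref{eq:decay}, this part is
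\[ O\big(t^{-\frac n4+1-\frac{n(p-1)}2+\frac{p\delta}2}\big)=o(t^{-n/4}). \]
This proves (D).

Finally, let $u$ be global with $0\in\Omega$. By Section \ref{sec:proof}, there are $S_j\to\infty$ such that the integral of $w^2+|\nabla w|^2+\tau z^2$ over $[S_j,S_j+1/2]\times\R^n$ tends to zero. By \eqref{eq:bound} and the Cauchy--Schwarz inequality, the same holds with any polynomial weight. So \eqref{eq:small} holds at arbitrarily large times.
\end{proof}

\subsection{The source term $|u|^p$}

\begin{proof}[Proof of Theorem \ref{Thm:source}]
Let $W\in\cS$ and $W_-=\min\{W,0\}$. Testing \eqref{eq:profile} with $\rho W_-$ gives $\int\rho|\nabla W_-|^2\leq k\int\rho W_-^2$. Since $k<n/2$, it follows from \eqref{eq:Poinc} that $W\geq0$. By the strong maximum principle, $\cS=\{0,W_*\}$.

For a global solution, Theorem \ref{Thm:main} now gives $\Omega=\{W_*\}$ or $\Omega=\{0\}$. The first case is (T), and the second leads to (D) by Proposition \ref{Prop:stable}. The two cases exclude each other because $k<n/2$. Condition \eqref{eq:small} is open in $X_R$, so the data of type (D) form an open set.

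Let $(n-1)(p-1)<4$. We show that the data of global solutions form a closed set. We use the $L^q$ norm with $q=(p+3)/2$, as in \cite{MZ}. With $\xi=0$ we have $|\frac d{dt}\|u\|_q^q|\leq q\sqrt{\sK\sP}$. So, by Lemma \ref{Lem:Levine}, $\|u(t)\|_q$ is bounded on $[0,T]$ in terms of $D$ and $T$. Since $q>n(p-1)/2$, the Gagliardo--Nirenberg inequality gives
\[ \sP\leq C(D,T)\,\sG^b\qquad\text{for some }b<1. \]
As $\sK+\sG\leq CD+C\sP$, the norm of a global solution in $H^1\times L^2$ is bounded on $[0,T]$ in terms of $D$ and $T$. By continuous dependence, this bound passes to limits of the data, and it excludes blow-up.

Assume also that $\int|u_0|^pu_0\,dx>0$. For large $\vareps_{}$-multiples of the data the energy is negative, so these are of type (B) by Lemma \ref{Lem:Levine}. Small multiples are of type (D). Let $\varepsilon_*$ be the first value of $\varepsilon$ for which $\varepsilon(u_0,u_1)$ is not of type (D). The corresponding solution is global by closedness, hence it is of type (T).
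\end{proof}

\begin{Example}
Let $f(u)=|u|^p$ with $p\leq p_\Fuj$, and let $u$ be global. The mass
\[ \int(u+u_t)\,dx=t^{\frac n2-k}\int(w+\tau z)\,dy \]
is nondecreasing, with derivative $\|u\|_p^p$. If $p<p_\Fuj$, it tends to zero by \eqref{eq:bound}. If $p=p_\Fuj$, integration of \eqref{eq:profile} gives $\cS=\{0\}$, and the mass tends to zero by Theorem \ref{Thm:main}. In both cases
\[ \int(u_0+u_1)\,dx=-\iint|u|^p\,dx\,dt. \]
For constant coefficients and finite energy solutions, this recovers the nonexistence results of \cite{TY,Zh,DL}.
\end{Example}

\subsection{Absorption}

In this subsection $f(u)=-|u|^{p-1}u$. All solutions are global, because the energy is coercive and nonincreasing.

\begin{Example}
If $p>p_\Fuj$, testing \eqref{eq:profile} with $\rho W$ and using \eqref{eq:Poinc} gives $\cS=\{0\}$. So every solution has property (D), in every dimension and for all energy-subcritical powers.

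If $1+2/(n+1)\leq p<p_\Fuj$, then $\cS=\{0,V,-V\}$. Indeed, the positive and negative parts of a sign-changing profile would span a plane on which $\int\rho|\nabla\phi|^2<k\int\rho\phi^2$. This is impossible, since the second eigenvalue of $-\rho^{-1}\dv(\rho\nabla)$ is $(n+1)/2\geq k$, see \cite{EK}. Hence, for data of any size, $w(s)$ converges to one of these three profiles.
\end{Example}

We need three known facts about the parabolic problem with $1<p<p_\Fuj$ and $m>0$.
\begin{itemize}
\item[(i)] The problem $U_t-\triangle U=f(U)$, $U(0)=m\delta_0$, has exactly one solution which belongs to $L^p((0,T)\times\R^n)$ for every $T$, see \cite{BF}.
\item[(ii)] For this solution, $t^kU(t,\sqrt t\,y)$ is positive and increases to $V(y)$ as $t\to\infty$, see \cite{KP}.
\item[(iii)] The only minimizers in $H^1_\rho$ of the coercive functional
\[ \cH(\phi)=\int\rho\Big(\frac12|\nabla\phi|^2-\frac k2\phi^2+\frac{|\phi|^{p+1}}{p+1}\Big) \]
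are $\pm V$, see \cite{EK}.
\end{itemize}
By \eqref{eq:profile}, $\cH(V)=-\frac{p-1}{2(p+1)}\int\rho V^{p+1}$.

\begin{proof}[Proof of Theorem \ref{Thm:abs}]
Let $\mu=k-n/2>0$ and $m=\int(u_0+u_1)\,dx$. In this proof the constants may depend on $(u_0,u_1)$, but not on $\varepsilon\leq1$. Note that $D\leq C\varepsilon^2$.

\emph{Growth of small solutions.} We put $L=I+\tau^{1/4}(H+kI)$. Since
\[ H+kI=\frac\tau2K+\frac12G+\frac P{p+1}+\tau\int\varrho\Big(kzw-\frac12(\Lambda w)^2\Big), \]
Young's inequality gives $L\geq M/4$ if $s_1$ is large. By Lemma \ref{Lem:id},
\[ L'-2\mu L\leq-\Big(G-\frac n2M\Big)-P-\tau^{1/4}K+k^2\tau^{1/4}M+\cR. \]
Using $G-\frac n2M\geq-\nu$ to absorb $\cR$, we obtain
\[ L'-2\mu L+P\leq C\tau^{1/4}L+\nu. \]
Gronwall's lemma yields $\int_{s_0}^\infty e^{-2\mu s}P\,ds\leq C\varepsilon^2$. By \eqref{eq:tail}, the same bound holds with $\int(1+|y|)^n|w|^{p+1}$ in place of $P$. We have $\|u\|_p^p\,dt=e^{-\mu s}\|w\|_p^p\,ds$. Hence H\"older's inequality, together with Lemma \ref{Lem:Levine} on $[0,e^{s_0}]$, gives
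\begin{equation}\label{eq:growth}
\int_0^t\|u\|_p^p\,dt'\leq C\varepsilon\,(\varepsilon t^\mu)^{\frac{p-1}{p+1}},\qquad t\geq1.
\end{equation}

\emph{The parabolic limit.} Let $T=\varepsilon^{-1/\mu}$ and $U^\varepsilon(t,x)=T^ku(Tt,\sqrt Tx)$. Then
\[ T^{-1}U^\varepsilon_{tt}+U^\varepsilon_t-\triangle U^\varepsilon=f(U^\varepsilon),\qquad (U^\varepsilon,T^{-1}U^\varepsilon_t)|_{t=0}=T^{n/2}(u_0,u_1)(\sqrt T\,\cdot). \]
By \eqref{eq:growth}, $\int_0^t\|U^\varepsilon\|_p^p\leq Ct^{\mu(p-1)/(p+1)}$ for $t\geq1/T$. This bound and Lemma \ref{Lem:comp} allow us to let $\varepsilon\to0$ in the weak formulation, up to $t=0$. Every limit is the solution $U$ in (i). Therefore $(\zeta w)(\log T+\cdot)$ converges, in the sense of Lemma \ref{Lem:comp}, to $w_*(s,y)=e^{ks}U(e^s,e^{s/2}y)$. By (ii), $w_*(s)\to V$ in $L^2_\rho\cap L^{p+1}_\rho$ as $s\to\infty$.

\emph{Trapping.} All distances are now taken in $L^2_\rho$. We first note that $V$ is isolated in $\cS$. Otherwise there would be profiles $W_j\to V$ with nonzero negative parts. After normalization in $L^2_\rho$, these parts are bounded in $H^1_\rho$, as in the proof of Theorem \ref{Thm:source}. So a subsequence converges to a function of norm one. But this function vanishes almost everywhere, since $V>0$, which is a contradiction.

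We fix $d\in(0,\|V\|_{L^2_\rho}/4)$ such that $V$ is the only profile within distance $2d$ of $V$. By (iii) and compactness, there is $\delta\in(0,d^2/8)$ such that $\cH(\phi)\leq\cH(V)+\delta$ forces $\phi$ to lie within distance $d$ of $V$ or of $-V$.

By Lemma \ref{Lem:id},
\[ H=\cH(\zeta w)+\cR,\qquad 2H=-I'-\frac{p-1}{p+1}P+\cR,\qquad I=\frac M2+\cR. \]
Let $S=\log T+S'$, and let $\chi\in\mathcal C_c^\infty(0,1)$ be nonnegative with integral one. Integrating by parts and using Fatou's lemma, we get
\[ \limsup_{\varepsilon\to0}\int\chi(s-S)H\,ds\leq\iint\rho\Big(\frac{\chi'(s-S')}4w_*^2-\frac{p-1}{2(p+1)}\chi(s-S')\,w_*^{p+1}\Big)dy\,ds. \]
The right-hand side tends to $\cH(V)$ as $S'\to\infty$. We choose $S'$ large and then $\varepsilon$ small. Then $H\leq\cH(V)+\delta/4$ somewhere in $[S,S+1]$, and $\zeta w$ lies within distance $d$ of $V$ at $s=S+1$. By Proposition \ref{Prop:bound}, $\int_S^\infty|\cR|\,ds$ is as small as we wish. Hence, by \eqref{eq:H}, each unit interval in $[S+1,\infty)$ contains a time $s$ at which
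\[ \cH(\zeta w(s))+\int_{S+1}^sK\leq\cH(V)+\delta. \]
At these times $\zeta w$ is within distance $d$ of $V$ or of $-V$. Moreover $\int_{S+1}^\infty K\leq\delta$. Since $\|\partial_s(\zeta w)\|^2_{L^2_\rho}\leq2K+\nu$, the function $\zeta w$ moves by at most $d$ on any interval of length two. So it never passes to $-V$, and it stays within distance $2d$ of $V$ for all $s\geq S+1$. Theorem \ref{Thm:main} now gives $\Omega=\{V\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BF} H. Brezis, A. Friedman, \emph{Nonlinear parabolic equations involving measures as initial conditions}, J. Math. Pures Appl. \textbf{62} (1983), 73--97.

\bibitem{BPT} H. Brezis, L.A. Peletier, D. Terman, \emph{A very singular solution of the heat equation with absorption}, Arch. Rational Mech. Anal. \textbf{95} (1986), 185--209.

\bibitem{BRS} N. Burq, G. Raugel, W. Schlag, \emph{Long time dynamics for damped Klein--Gordon equations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017), 1447--1498.

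\bibitem{CMY} R. C\^ote, Y. Martel, X. Yuan, \emph{Long-time asymptotics of the one-dimensional damped nonlinear Klein--Gordon equation}, Arch. Ration. Mech. Anal. \textbf{239} (2021), 1837--1874.

\bibitem{DL} M. D'Abbicco, S. Lucente, \emph{A modified test function method for damped wave equations}, Adv. Nonlinear Stud. \textbf{13} (2013), 867--892.

\bibitem{DH} C. Dohmen, M. Hirose, \emph{Structure of positive radial solutions to the Haraux--Weissler equation}, Nonlinear Anal. \textbf{33} (1998), 51--69.

\bibitem{EK} M. Escobedo, O. Kavian, \emph{Variational problems related to self-similar solutions of the heat equation}, Nonlinear Anal. \textbf{11} (1987), 1103--1133.

\bibitem{FM} P.C. Fife, J.B. McLeod, \emph{The approach of solutions of nonlinear diffusion equations to travelling front solutions}, Arch. Rational Mech. Anal. \textbf{65} (1977), 335--361.

\bibitem{GJ} T. Gallay, R. Joly, \emph{Global stability of travelling fronts for a damped wave equation with bistable nonlinearity}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 103--140.

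\bibitem{GR} T. Gallay, G. Raugel, \emph{Scaling variables and asymptotic expansions in damped wave equations}, J. Differential Equations \textbf{150} (1998), 42--97.

\bibitem{GV} J. Ginibre, G. Velo, \emph{The global Cauchy problem for the non linear Klein--Gordon equation}, Math. Z. \textbf{189} (1985), 487--505.

\bibitem{GV2} J. Ginibre, G. Velo, \emph{The global Cauchy problem for the non linear Klein--Gordon equation II}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{6} (1989), 15--35.

\bibitem{Ha} M.A. Hamza, \emph{Asymptotically self-similar solutions of the damped wave equation}, Nonlinear Anal. \textbf{73} (2010), 2897--2916.

\bibitem{HW} A. Haraux, F.B. Weissler, \emph{Non-uniqueness for a semilinear initial value problem}, Indiana Univ. Math. J. \textbf{31} (1982), 167--189.

\bibitem{HKN} N. Hayashi, E.I. Kaikina, P.I. Naumkin, \emph{Damped wave equation in the subcritical case}, J. Differential Equations \textbf{207} (2004), 161--194.

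\bibitem{INZ} R. Ikehata, K. Nishihara, H. Zhao, \emph{Global asymptotics of solutions to the Cauchy problem for the damped wave equation with absorption}, J. Differential Equations \textbf{226} (2006), 1--29.

\bibitem{KP} S. Kamin, L.A. Peletier, \emph{Singular solutions of the heat equation with absorption}, Proc. Amer. Math. Soc. \textbf{95} (1985), 205--210.

\bibitem{Kar} G. Karch, \emph{Selfsimilar profiles in large time asymptotics of solutions to damped wave equations}, Studia Math. \textbf{143} (2000), 175--197.

\bibitem{Kav} O. Kavian, \emph{Remarks on the large time behaviour of a nonlinear diffusion equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{4} (1987), 423--452.

\bibitem{Kaw} T. Kawanago, \emph{Asymptotic behavior of solutions of a semilinear heat equation with subcritical nonlinearity}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{13} (1996), 1--15.

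\bibitem{Le} H.A. Levine, \emph{Some additional remarks on the nonexistence of global solutions to nonlinear wave equations}, SIAM J. Math. Anal. \textbf{5} (1974), 138--146.

\bibitem{Ma} A. Matsumura, \emph{On the asymptotic behavior of solutions of semi-linear wave equations}, Publ. Res. Inst. Math. Sci. \textbf{12} (1976), 169--189.

\bibitem{MZ} F. Merle, H. Zaag, \emph{Determination of the blow-up rate for the semilinear wave equation}, Amer. J. Math. \textbf{125} (2003), 1147--1164.

\bibitem{Mu} C.B. Muratov, \emph{A global variational structure and propagation of disturbances in reaction-diffusion systems of gradient type}, Discrete Contin. Dyn. Syst. Ser. B \textbf{4} (2004), 867--892.

\bibitem{NS} Y. Naito, T. Suzuki, \emph{Radial symmetry of self-similar solutions for semilinear heat equations}, J. Differential Equations \textbf{163} (2000), 407--428.

\bibitem{NO} M. Nakao, K. Ono, \emph{Existence of global solutions to the Cauchy problem for the semilinear dissipative wave equations}, Math. Z. \textbf{214} (1993), 325--342.

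\bibitem{NZ} K. Nishihara, H. Zhao, \emph{Decay properties of solutions to the Cauchy problem for the damped wave equation with absorption}, J. Math. Anal. Appl. \textbf{313} (2006), 598--610.

\bibitem{TY} G. Todorova, B. Yordanov, \emph{Critical exponent for a nonlinear wave equation with damping}, J. Differential Equations \textbf{174} (2001), 464--489.

\bibitem{Ya} E. Yanagida, \emph{Uniqueness of rapidly decaying solutions to the Haraux--Weissler equation}, J. Differential Equations \textbf{127} (1996), 561--570.

\bibitem{Zh} Q.S. Zhang, \emph{A blow-up result for a nonlinear wave equation with damping: the critical case}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{333} (2001), 109--114.

\end{thebibliography}
\end{document}
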